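\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{cor}{Corollary}
\newtheorem*{remark}{Remark}
\newtheorem*{definition}{Definition}
\newtheorem*{question}{Question}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}

\title[Volume growth at every scale]{Sharp volume estimates at every scale on K\"ahler manifolds with nonnegative bisectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $M^n$ be a complete noncompact K\"ahler manifold with nonnegative bisectional curvature whose universal cover does not split. Liu proved that one nonconstant holomorphic function of polynomial growth forces maximal volume growth. We prove an inequality for holomorphic functions of arbitrary growth which contains his theorem. It gives $V(r)\geq cr^{2n}d^{-n}(\log r)^{1-n}$ for the volume of the ball of radius $r$, where $d$ is the degree of the function at scale $r$. When $M$ is biholomorphic to $\C^n$, we also prove $V(r)\bar S(r)^n\leq C(\log r)^{n-1}$, where $\bar S$ is the average scalar curvature. In both estimates the exponent of the logarithm is optimal. This is shown by new complete metrics of positive bisectional curvature on $\C^n$. In particular, the scale by scale form of Ni's conjecture is false.
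\end{abstract}
\maketitle

\section{\bf{Introduction}}
Yau's program on complete K\"ahler manifolds with nonnegative bisectional curvature asks how their geometry at infinity is reflected in their holomorphic functions. In \cite{N}, Ni conjectured that, if the curvature is positive somewhere, three properties are equivalent: the existence of a nonconstant holomorphic function of polynomial growth, maximal volume growth, and quadratic decay of the average scalar curvature. Our starting point is the following part of the conjecture.

\begin{theorem}[Liu \cite{L2}]\label{thmL}
Let $M^n$ be a complete noncompact K\"ahler manifold with nonnegative bisectional curvature, whose universal cover is not a product of two K\"ahler manifolds. If $M$ carries a nonconstant holomorphic function of polynomial growth, then $\Vol(B(p,r))\geq cr^{2n}$.
\end{theorem}

The other implications are proved in \cite{N}\cite{NT2}\cite{L3}. Under maximal volume growth, exact formulas relate the degrees of holomorphic functions, the volume ratio and the curvature decay \cite{L4}\cite{S}. Less is known without this assumption. For positive bisectional curvature, Chen and Zhu \cite{CZ} showed that the volume grows at least like $r^n$ and that the average curvature decays at least like $1/r$. Datar, Pingali and Seshadri \cite{DPS} recently proved that $\int_M\Ric^n$ is finite.

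\begin{definition}
Fix $p\in M$ and write $B_r=B(p,r)$. Let $V(r)$ be the volume of $B_r$ and $\bar S(r)$ the average of the scalar curvature $S$ over $B_r$. For a nonconstant holomorphic function $f$, let $M_f(r)=\sup_{B_r}|f|$. The degree of $f$ at scale $r$ is
$$d_f(r)=\log\frac{M_f(2r)}{M_f(r)}.$$
\end{definition}
By the three circle theorem \cite{L1}, $d_f$ is nondecreasing, and it is bounded exactly when $f$ has polynomial growth. So Ni's conjecture says that $d_f(r)$, $r^2V(r)^{-1/n}$ and $r^2\bar S(r)$ are bounded or unbounded together, for a suitable $f$. It is natural to compare these quantities at each scale.

\begin{question}
Let $M$ satisfy the geometric assumptions of theorem \ref{thmL}, and let $f$ be a nonconstant holomorphic function. Is it true that for all large $r$,
\begin{equation}\label{eqQ}
V(r)\geq\frac{cr^{2n}}{d_f(r)^n}\qquad\text{and}\qquad V(r)\bar S(r)^n\leq C\,?
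\end{equation}
\end{question}
Both inequalities hold under maximal volume growth. By direct computation, they also hold for the $U(n)$-invariant metrics studied by Wu and Zheng \cite{WZ}. For $n=1$, the second is the Cohn-Vossen inequality. We show that for $n\geq2$ both are false, and we find the exact power of $\log r$ by which they can fail.

\begin{theorem}\label{thm1}
Let $M^n$, $n\geq2$, be a complete noncompact K\"ahler manifold with nonnegative bisectional curvature, whose universal cover is not a product of two K\"ahler manifolds. Let $f$ be any nonconstant holomorphic function on $M$. There is a constant $C$ such that for all $r\geq2$,
\begin{equation}\label{eqmain}
\int_1^r\Big(\frac{s^{2n}}{V(s)\,d_f(s)}\Big)^{\frac1{n-1}}\frac{ds}{s}\leq C\log\frac{M_f(r)}{M_f(1)}.
\end{equation}
\end{theorem}
\begin{remark}
If $f$ has polynomial growth, then $d_f$ is bounded and the right side is $O(\log r)$. Hence the nondecreasing function $s^{2n}/V(s)$ is bounded. This is theorem \ref{thmL}.
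\end{remark}

\begin{cor}\label{cor1}
Under the assumptions of theorem \ref{thm1}, for all large $r$,
$$V(r)\geq\frac{c\,r^{2n}}{d_f(r)\,(\log M_f(r))^{n-1}}\geq\frac{c'\,r^{2n}}{d_f(r)^n(\log r)^{n-1}}.$$
\end{cor}

\begin{cor}\label{cor2}
Under the assumptions of theorem \ref{thm1}, for all large $r$ and all $R\geq2r$,
$$V(r)\geq c\,r^{2n}\Big(\frac{\log(R/r)}{\log M_f(R)}\Big)^n.$$
For instance, if $\log M_f(r)=O((\log r)^{1+\beta})$ with $\beta\geq0$, then $V(r)\geq cr^{2n}(\log r)^{-n\beta}$.
\end{cor}

For the curvature we have the following estimate.

\begin{theorem}\label{thm2}
Let $M$ be as in theorem \ref{thm1}, and suppose it is biholomorphic to $\C^n$. Then for all $r\geq2$,
$$V(r)\,\bar S(r)^n\leq C(\log r)^{n-1}.$$
\end{theorem}
\begin{remark}
According to the recent preprint \cite{O}, the extra hypothesis is automatic when the bisectional curvature is positive. We do not use that result.
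\end{remark}

The next theorem shows that the exponent $n-1$ cannot be lowered in corollary \ref{cor1} or in theorem \ref{thm2}.

\begin{theorem}\label{thm3}
For each $n\geq2$, there are a complete K\"ahler metric on $\C^n$ with positive bisectional curvature, a constant $C$, and sequences $r_k,r_k'\to\infty$ such that
$$V(r_k)\leq\frac{r_k^{2n}\,(\log\log r_k)^C}{d_{z_1}(r_k)^n(\log r_k)^{n-1}},\qquad
V(r'_k)\,\bar S(r'_k)^n\geq\frac{(\log r'_k)^{n-1}}{(\log\log r'_k)^C}.$$
In particular, both inequalities in (\ref{eqQ}) fail.
\end{theorem}
\begin{remark}
Two points are left open. We do not know whether the powers of $\log\log r$ can be removed from theorem \ref{thm3}, nor whether theorem \ref{thm2} holds with no assumption on the complex structure.
\end{remark}

Liu's proof of theorem \ref{thmL} passes to Gromov-Hausdorff limits. We use pluripotential theory instead, and we allow the complex Hessian of our functions to be slightly negative. As in \cite{L2}, the nonsplitting assumption enters only through the heat flow method of Ni and Tam \cite{NT1}. Bounding the volume from below by a Monge-Amp\`ere mass is an idea of \cite{CZ}. To add up the contributions of different scales, we use the energy of envelopes, in the spirit of Berman and Boucksom \cite{BBo}. The argument applies to every analytic subvariety of $M$ (proposition \ref{propZ}), and theorem \ref{thm1} is the case of a level set of $f$.

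Theorem \ref{thm2} rests on the convexity of the K-energy \cite{BB} along a geodesic which concentrates at $p$. This is modelled on the deformation to the normal cone \cite{RT} and on the Legendre transform of geodesics \cite{RW}. The metrics in theorem \ref{thm3} are close to products of $n$ rotationally symmetric surfaces. The factors are coupled only through the size of their tips, so one factor can become thin earlier than the others.

\section{\bf{Preliminary results}}
In sections 2 to 4, $(M,\omega)$ is as in theorem \ref{thm1} and $\varrho$ is the distance from $p$. Positive constants $c,C$ may change from line to line. They may depend on $M$, $p$, and the given function or subvariety, but never on the radius. We put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\overline\partial$, so that $(dd^c\log|z|^2)^n$ is the unit mass at $0$, and $\Ric=-dd^c\log\det g$. For a closed $(1,1)$-form $\theta$, let $\theta_u=\theta+dd^cu$. A quasi-plurisubharmonic function $u$ is $\theta$-psh if $\theta_u\geq0$. We write
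$$N_u(r)=\max_{\overline{B}_r}u.$$
Recall that $dd^c\varrho^2\leq C\omega$ in the sense of currents \cite{LW}.

The first lemma is the three circle theorem of \cite{L1} with an error term. The proof is the same.
\begin{lemma}\label{lm3c}
There is a constant $C_0$ such that, if $a>0$ and $u$ is $a\omega$-psh on $M$, then $N_u(s)+C_0as^2$ is convex in $\log s$.
\end{lemma}
\begin{proof}
Otherwise $N_u-F$ has a local maximum at some $s_0>0$, where $F(s)=b_0+b_1\log s-C_0as^2$. Note that $F''+F'/s=-4C_0a<0$. Since $N_u$ is nondecreasing, $F(s)\geq F(s_0)$ for $s$ slightly larger than $s_0$. Hence $F'(s_0)>0$. It follows that $N_u(s_0)$ is attained at a point $x\in\partial B_{s_0}$, and that $u-F(\varrho)$ has a local maximum at $x$. By the second variation formula, $\nabla^2\varrho(J\nabla\varrho,J\nabla\varrho)\leq1/\varrho$ in the barrier sense. So the trace of $\nabla^2F(\varrho)$ on the complex line through $\nabla\varrho$ is at most $-4C_0a$. For large $C_0$, this contradicts $dd^cu\geq-a\omega$.
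\end{proof}

Next we give a quantitative form of a theorem of Ni and Tam \cite{NT1}. For a positive $(1,1)$-current $T$, let $\|T\|$ be its trace measure.
\begin{lemma}\label{lmheat}
Let $h$ be a bounded $a\omega$-psh function with compact support. Then $e^{\tau\Delta}h$ is $a\omega$-psh for all $\tau>0$. Moreover, with $c$ independent of $a$ and $h$,
$$a\omega+dd^ce^{\Delta}h\geq c\,\|a\omega+dd^ch\|(B_3)\,\omega\quad\text{on }B_1.$$
\end{lemma}
\begin{proof}
Let $H$ be the scalar heat kernel, and $\mathbf H(x,y,\tau)$ the heat kernel of the Hodge Laplacian on $(1,1)$-forms. As $M$ is complete and K\"ahler, the heat semigroup commutes with $dd^c$ on compactly supported data, with the trace, and with multiplication by $\omega$. Also $\int H\,dy=1$. Therefore
$$a\omega+dd^ce^{\tau\Delta}h=\int_M\mathbf H(\cdot,y,\tau)\,(a\omega+dd^ch)(y).$$
In a frame which diagonalizes a real $(1,1)$-form with eigenvalues $\lambda_i$, the curvature term of the heat equation has diagonal entries $\sum_jR_{i\bar ij\bar j}(\lambda_j-\lambda_i)$. By Hamilton's maximum principle \cite{H}, the Dirichlet problem on a bounded domain preserves nonnegativity. Since $\mathbf H$ is the limit of the Dirichlet kernels, it also preserves nonnegativity. This proves the first statement.

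Let $\xi\geq0$ be a form of trace one at $y$. Then $\mathbf H(\cdot,y,\cdot)\xi$ is a nonnegative solution with trace $H>0$. Suppose it is degenerate somewhere. By the strong maximum principle (\cite[section 8]{H}, see also \cite{NT1}), at some earlier time its kernel is a parallel complex subbundle of rank between $1$ and $n-1$. Then the universal cover splits, a contradiction. So $\mathbf H(x,y,1)\xi$ is positive definite. By compactness, it is at least $c\omega$ for all $x\in\overline B_1$, $y\in\overline B_3$ and all such $\xi$.
\end{proof}

\begin{lemma}\label{lmcut}
For each $R>0$ there is a smooth function $0\leq\chi_R\leq1$, equal to $1$ on $\overline B_R$ and compactly supported in $B_{3R/2}$, with $|dd^c\chi_R|\leq CR^{-2}$.
\end{lemma}
\begin{proof}
Let $h=\max(2-\varrho^2/R^2,0)$ and $k=e^{\delta R^2\Delta}h$. The Lipschitz constant of $h$ is $O(1/R)$. Hence $|\nabla k|\leq C/R$, and $|k-h|\leq1/4$ for a small $\delta=\delta(n)$. Lemma \ref{lmheat} gives $dd^ck\geq-CR^{-2}\omega$. The Li-Yau inequality \cite{LY}, applied to the positive solution $3-e^{\tau\Delta}h$, gives $\Delta k\leq CR^{-2}$. Thus $|dd^ck|\leq CR^{-2}$. Now compose $k$ with a function which is $0$ on $(-\infty,1/3]$ and $1$ on $[2/3,\infty)$.
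\end{proof}

We need two standard facts about Riesz measures.
\begin{lemma}\label{lmriesz}
(a) Let $u\not\equiv-\infty$ be quasi-plurisubharmonic with $\Delta u\geq\mu-a$, where $\mu\geq0$ is a measure and $a\geq0$. Then
$$\frac{r^2\mu(B_r)}{V(r)}\leq C\big(N_u(2r)-N_u(r)+ar^2\big).$$
(b) There are $a_0,c>0$ with the following property. If $0\leq a\leq a_0$, $u$ is $a\omega$-psh and $N_u(2)-N_u(1)\geq1/2$, then
$$\|a\omega+dd^c\max(u,N_u(1))\|(B_3)\geq c.$$
\end{lemma}
\begin{proof}
(a) The function $k=N_u(2r)-u$ is nonnegative on $B_{2r}$, and $\Delta k\leq a$. By the weak Harnack inequality \cite{SC}, its average over $B_{3r/2}$ is at most $C(N_u(2r)-N_u(r)+ar^2)$. Now use $\mu(B_r)\leq\int(a\chi_r-k\Delta\chi_r)$.

(b) Let $k=\max(u-N_u(1),0)$. Let $\mu=\Delta k+Ca\geq0$ be the constant multiple of $\|a\omega+dd^ck\|$. Let $G$ be the Green operator of a smooth domain $\Omega$ with $\overline B_2\subset\Omega\Subset B_3$. Then $k=k_0-G\mu+Ca\,G1$, where $k_0\geq0$ is harmonic. On $B_1$ we have $k=0$, so $k_0\leq G\mu$ there. Integrating over $B_1$ and using the Harnack inequality, we get $k_0\leq C\mu(\Omega)$ on $\overline B_2$. Hence $1/2\leq C\mu(\Omega)+Ca$.
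\end{proof}

\begin{definition}
A smooth function $v$ on $M$ is an $(a,L)$-weight if $0\leq v\leq2L$, $v$ is $a\omega$-psh, and $a\omega+dd^cv\geq c_0\omega$ on $B_1$. Here $c_0$ is the product of the constants $c$ in lemma \ref{lmheat} and lemma \ref{lmriesz}(b).
\end{definition}

\begin{lemma}\label{lmweight}
Let $u$ be plurisubharmonic on $M$ with $N_u(2)-N_u(1)=1$. Let $r\geq6$ and $L=N_u(r)-N_u(1)$. Then there is an $(a,L)$-weight with $a=CL/r^2$.
\end{lemma}
\begin{proof}
Put $k=\max(u-N_u(1),0)$. On $B_r$, define $h=\max\big(k+2Lr^{-2}(9-\varrho^2),0\big)$. This function vanishes near $\partial B_r$, and we extend it by zero. Then $0\leq h\leq2L$, $h$ is $a\omega$-psh, and $a\omega+dd^ch\geq dd^ck$ on $B_3$. By lemma \ref{lmheat} and lemma \ref{lmriesz}(b), $v=e^\Delta h$ has the required properties.
\end{proof}

Finally we recall the Monge-Amp\`ere energy. Let $X$ be a complex manifold of dimension $q$ with a smooth closed $(1,1)$-form $\theta\geq0$. For a bounded $\theta$-psh function $h$ with compact support, let
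$$\E(h)=\frac1{q+1}\sum_{j=0}^q\int_Xh\,\theta_h^j\wedge\theta^{q-j},$$
where the products are those of Bedford and Taylor \cite{BT}. Integration by parts gives the concavity inequality
\begin{equation}\label{eqE}
\E(h_1)\leq\E(h_2)+\int_X(h_1-h_2)\,\theta_{h_2}^q.
\end{equation}
As the supports are compact, the proof is the one used on compact manifolds \cite{BBo}. We also use the following local fact \cite[chapter 3]{GZ}: if $h_1\leq h_2$ are bounded and $\theta$-psh, then
\begin{equation}\label{eqD}
\theta_{h_1}^q\leq\theta_{h_2}^q\quad\text{on }\{h_1=h_2\}.
\end{equation}

\section{\bf{Proof of theorem \ref{thm1}}}

\begin{prop}\label{propZ}
Let $f$ be a nonconstant holomorphic function on $M$. Let $Z\ni p$ be a closed analytic subset of pure dimension $q$, $1\leq q\leq n$. Then for all $r\geq2$,
$$\int_1^r\Big(\frac{s^{2q}}{\Vol(Z\cap B_s)}\Big)^{\frac1q}\frac{ds}s\leq C\log\frac{M_f(r)}{M_f(1)}.$$
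\end{prop}
\begin{proof}
We may assume $r\geq6$. Apply lemma \ref{lmweight} to $u=\log|f|/d_f(1)$. We get an $(a,L)$-weight $v$, where $a=CL/r^2$ and $L\geq1$ is a fixed multiple of $\log(M_f(r)/M_f(1))$.

Let $\pi:X\to Z$ be a resolution of singularities. We pull back $\omega$, $v$ and $\chi_R$ to $X$ without changing the notation. Put $\theta=a\omega$, $X_s=\pi^{-1}(B_s)$ and
$$\kappa(s)=s^2\Big(\int_{X_s}\omega^q\Big)^{-1/q},\qquad m=c_0^q\int_{X_1}\omega^q>0.$$
We have to show $\int_1^r\kappa(s)\,ds/s\leq CL$.

Let $\PP$ be the set of bounded $\theta$-psh functions $h\leq0$ on $X$ with compact support. Since $\pi$ is proper, for every $A>0$ we have $-A\chi_R\in\PP$ when $R$ is large. We shall compare two estimates for the energy of a function which is very negative on $X_1$.

\begin{claim}\label{cl1}
If $h\in\PP$ and $h\leq-D$ on $X_1$, where $D\geq2L$, then $\E(h)\leq-m(D-2L)$.
\end{claim}
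\begin{proof}
Let $h_0=\max(h,v-2L)\in\PP$. On the open set $X_1$ we have $h_0=v-2L$. So $\theta_{h_0}^q\geq c_0^q\omega^q$ and $h-h_0\leq2L-D$ there. Also $h\leq h_0$ everywhere, and $\E(h_0)\leq0$. The claim follows from (\ref{eqE}).
\end{proof}

\begin{claim}\label{cl2}
There is $\epsilon>0$, independent of $r$, with the following property. Let $s\geq1$ and $b=\epsilon\kappa(2s)$, and suppose $as^2\leq b$. Let $h\in\PP$ satisfy $h\leq-D$ on $\pi^{-1}(\overline B_{2s})$, where $D\geq0$. Then there is $h'\in\PP$ with
$$h'\leq-D-b\ \text{ on }\pi^{-1}(\overline B_s),\qquad\E(h')\geq\E(h)-\frac{mb}2.$$
\end{claim}
\begin{proof}
Let $\psi=-D-b\chi_s$ on $X_{2s}$, and $\psi=0$ elsewhere. This function is upper semicontinuous, and its lower regularization satisfies $\psi_*\geq h-b\chi_s$. Let $h'$ be the largest $\theta$-psh function below $\psi$. It lies above some $-A\chi_R$, so $h'\in\PP$. By balayage on small balls \cite{BT}, $\theta_{h'}^q$ vanishes on the open set $\{h'<\psi_*\}$. Thus (\ref{eqE}) gives
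$$\E(h)-\E(h')\leq\int_X(h-h')\,\theta_{h'}^q\leq b\int_{X_{2s}\cap\{h'=\psi\}}\theta_{h'}^q.$$
By lemma \ref{lmcut} and $as^2\leq b$, there is a form $\theta'=Cbs^{-2}\omega\geq\theta$ such that $0\leq\theta'_\psi\leq2\theta'$ on $X_{2s}$. By (\ref{eqD}), on $X_{2s}\cap\{h'=\psi\}$ we have
$$\theta_{h'}^q\leq(\theta'_{h'})^q\leq(\theta'_\psi)^q\leq(2\theta')^q.$$
So the last integral is at most $(8C\epsilon)^q$. This is at most $m/2$ if $\epsilon$ is small.
\end{proof}

Consider the integers $j\geq0$ with $2^j\leq r$, and let $b_j=\epsilon\kappa(2^{j+1})$. The ratio $b_j/4^j$ is nonincreasing. So the $j$ with $a4^j\leq b_j$ form an initial segment $0\leq j\leq J$, possibly empty. Start with $h=0$ and $D=0$, and apply claim \ref{cl2} for $s=2^J,2^{J-1},\dots,1$ in turn. We obtain $h\in\PP$ with
$$h\leq-D\ \text{ on }X_1,\qquad\E(h)\geq-\frac{mD}2,\qquad D=\sum_{j\leq J}b_j.$$
Claim \ref{cl1} now implies $D\leq4L$. For the remaining $j$ we have $b_j<a4^j$, and these terms add up to at most $Car^2\leq CL$. Since $\kappa(s)\leq4\kappa(2^j)$ on $[2^j,2^{j+1}]$ and $\kappa(1)\leq CL$, the proposition follows.
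\end{proof}

\emph{Proof of theorem \ref{thm1}:}
Let $f_0=f-f(p)$ and $Z=\{f_0=0\}$. As $M_f(s)\to\infty$ and $d_f(s)\geq d_f(1)>0$, we have $d_{f_0}(s)\leq Cd_f(s)$ for $s\geq1$. Apply lemma \ref{lmriesz}(a) to $\log|f_0|$. By the Poincar\'e-Lelong formula,
$$\Vol(Z\cap B_s)\leq Cs^{-2}V(s)\,d_f(s).$$
Substituting this into proposition \ref{propZ} with $q=n-1$, we obtain (\ref{eqmain}). \qed

\section{\bf{Proof of theorem \ref{thm2}}}
Identify $M$ with $\C^n$ so that $p=0$, and write $\omega=dd^c\varphi$. Fix a cut-off function $0\leq\eta\leq1$, equal to $1$ near $0$ and supported in $B_1\cap\{|z|^2<1/2\}$. For $0\leq\delta\leq1/2$, we have $dd^c(\eta\log(|z|^2+\delta))\geq-C\omega$ with $C$ independent of $\delta$.

\begin{lemma}\label{lmH}
If there is an $(a,L)$-weight with $a\leq1$, then $r^2\bar S(r)\leq C(1+L+ar^2)$ for all $r\geq1$.
\end{lemma}
\begin{proof}
Let $v$ be the weight. For a large fixed $A$, the function $A(a\varphi+v)+n\eta\log|z|^2$ is plurisubharmonic, and its complex Hessian is at least $\omega$ on $B_1$. With this weight, solve $\overline\partial\xi=\overline\partial\eta\wedge dz$ by the $L^2$ estimate for $(n,1)$-forms \cite{D}, where $dz=dz_1\wedge\dots\wedge dz_n$. Then $\sigma=\eta\,dz-\xi$ is a holomorphic $n$-form with
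$$\sigma(0)=dz,\qquad\int_M|\sigma|^2e^{-Aa\varphi}\leq Ce^{2AL}.$$
Let $u=\log|\sigma|^2-Aa\varphi$. Then $u(p)\geq-C$ and $dd^cu\geq\Ric-Aa\omega$. By Jensen's inequality, the average of $\max(u,0)$ over $B_{4r}$ is at most $C(1+L)$. The mean value inequality gives $N_u(2r)\leq C(1+L+ar^2)$. Now apply lemma \ref{lmriesz}(a).
\end{proof}

The Busemann function of a ray from $p$ is plurisubharmonic \cite{W}, and its maximum on $\overline B_s$ is $s$. By lemma \ref{lmweight}, there is a $(C/R,R)$-weight for every $R\geq6$. In particular, $\bar S(r)\leq C/r$ for large $r$.

We use the following facts on a compact K\"ahler manifold $(X^n,\Theta)$. Let $u$ be smooth with $\Theta_u>0$. The weak geodesic $(\phi_s)_{0\leq s\leq\ell}$ from $0$ to $u$ is the largest $\Theta$-psh function on $X\times\{0<\mathrm{Re}\,s<\ell\}$ which is independent of $\mathrm{Im}\,s$ and has boundary values $0$ and $u$. It is Lipschitz and convex in $s$, and $\E(\phi_s)$ is affine \cite{C}. Let $\bar s=n\int\Ric\wedge\Theta^{n-1}/\int\Theta^n$. The K-energy of $u$ is $\mathcal F(u)+\bar s\,\E(u)$, where
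$$\mathcal F(u)=\int_X\log\frac{\Theta_u^n}{\Theta^n}\,\Theta_u^n-\sum_{j=0}^{n-1}\int_Xu\,\Ric\wedge\Theta_u^j\wedge\Theta^{n-1-j}.$$
Berman and Berndtsson \cite[theorem 1.1 and section 3]{BB} proved the subslope inequality
$$\mathcal F(u)+\bar s\,\E(u)\geq-\ell\int_X\dot\phi_0\,\big(n\,\Ric\wedge\Theta^{n-1}-\bar s\,\Theta^n\big).$$
By (\ref{eqE}), $\E(u)/\ell=\E(\phi_s)/s\leq\int(\phi_s/s)\Theta^n$. Letting $s\to0$, we find that if $\bar s\geq0$, then
\begin{equation}\label{eqBB}
\mathcal F(u)\geq n\ell\int_X(-\dot\phi_0)\,\Ric\wedge\Theta^{n-1}.
\end{equation}

\emph{Proof of theorem \ref{thm2}:}
We may assume that $r$ is large and $\bar S(r)>0$. With a constant $\epsilon\in(0,1)$ to be chosen, put
$$a=\frac{\epsilon\,\bar S(r)}{\log r},\qquad\theta=a\omega.$$
Note that $a\leq C/r$ is small.

First we construct a potential which concentrates at $p$. Take a large fixed multiple of a $(C/R,R)$-weight, with $R$ very large, and subtract a constant. This gives a bounded smooth $\frac12\theta$-psh function $v\leq-2$, such that $v+\eta\log(|z|^2+\delta)$ is $\frac12\theta$-psh for all $0<\delta\leq1/2$. Choose $A>2-\inf v$, and then $R'\geq1$ such that $-A\chi_{R'}$ is $\frac12\theta$-psh. Let $u_0$ be a regularized maximum of $v$ and $-A\chi_{R'}$. Then $u_0\leq0$ has compact support and equals $v$ on $B_1$. For $\ell\geq1$, let
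$$u_\ell=u_0+\eta\log(|z|^2+e^{-\ell}).$$
These functions are nonpositive, $\theta_{u_\ell}>0$, and their supports lie in a compact set $K$ independent of $\ell$.

Glue $a\varphi$ to a large multiple of $\log(1+|z|^2)$, minus a constant, by a regularized maximum on a distant shell. We get a K\"ahler form $\Theta$ on $\C P^n$ which equals $\theta$ near $K\cup\overline B_r$. Here $\bar s>0$. Let $\phi_s$, $0\leq s\leq\ell$, be the weak geodesic from $0$ to $u_\ell$. Then $u_\ell\leq\phi_s\leq0$. So $\dot\phi_0\leq0$, and $\dot\phi_0=0$ outside $K$. Define
$$h=\inf_{0\leq s\leq\ell}\Big(\phi_s+\frac s2\Big).$$
Then $u_\ell\leq h\leq0$. By Kiselman's minimum principle, $h$ is $\theta$-psh on $M$.

\begin{claim}\label{cl3}
If $\epsilon$ is small, independently of $r$, then $h<0$ on $B_r$ for all large $\ell$.
\end{claim}
\begin{proof}
Suppose $N_h(r)=0$ for arbitrarily large $\ell$. By lemma \ref{lm3c}, $\tilde N(s)=N_h(s)+C_0as^2$ is convex in $\log s$. Also $\tilde N(2r)-\tilde N(r)=3C_0ar^2$. Hence
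$$L:=-N_h(1)\leq Car^2\log r.$$
This bound does not depend on $\ell$. On the other hand, $h\leq u_\ell+\ell/2\leq1-\ell/2$ where $|z|^2\leq e^{-\ell}$. This set contains a geodesic ball of radius $ce^{-\ell/2}$ about $p$. By convexity again, $\tilde N(2)-\tilde N(1)\geq\log2-o(1)$ as $\ell\to\infty$. Since $a$ is small, $N_h(2)-N_h(1)\geq1/2$ for large $\ell$. In particular $L\geq1/2$.

By lemma \ref{lmriesz}(b) and lemma \ref{lmheat}, $L+e^\Delta\max(h,-L)$ is an $(a,L)$-weight. Lemma \ref{lmH} gives
$$r^2\bar S(r)\leq Car^2\log r=C\epsilon\,r^2\bar S(r).$$
This is impossible when $C\epsilon<1$.
\end{proof}

At a point where $h<0$, the convexity of $\phi_s$ in $s$ implies $\dot\phi_0<-1/2$. As $\Ric\geq0$ on $K$, (\ref{eqBB}) yields
\begin{equation}\label{eqF}
\frac n2\int_{B_r}\Ric\wedge\theta^{n-1}\leq\limsup_{\ell\to\infty}\frac{\mathcal F(u_\ell)}\ell.
\end{equation}
We estimate the right side with $r$ fixed. Away from $0$, the functions $u_\ell$ converge smoothly. Near $0$, the integrands in the second term of $\mathcal F(u_\ell)$ are $O(|z|^{2-2n}|\log|z||)$, uniformly in $\ell$. So this term is bounded. In the first term, $\log(\Theta_{u_\ell}^n/\Theta^n)\leq n\ell+O(1)$. By Stokes' theorem, the mass of $\Theta_{u_\ell}^n$ on $\{|z|<\delta\}$ tends to $1$ as $\ell\to\infty$ and then $\delta\to0$. Hence the right side of (\ref{eqF}) is at most $n$. Therefore $a^{n-1}V(r)\bar S(r)\leq C$. By the definition of $a$, this is the desired estimate. \qed

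\section{\bf{Proof of theorem \ref{thm3}}}

\begin{definition}
Smooth functions $m_1,\dots,m_n$ on a half line $[y_0,\infty)$, $y_0\geq2$, are admissible if each derivative of each $m_i'$ is bounded and
$$\frac{(\log y)^4}y\leq m_i'(y)\leq\frac12,\qquad m_i''(y)\leq-\frac1{y^2},\qquad|m_i(y)-m_j(y)|\leq C\log y.$$
Let $R_i(y)=\int_{y_0}^ye^{m_i/2}$, let $x_i(r)$ be the inverse function, and put $d_i(r)=rx_i'(r)$.
\end{definition}
The function $L_i(r)=e^{m_i(x_i(r))/2}=r/d_i(r)$ has derivative $m_i'(x_i(r))/2$. So it is positive, increasing and concave on $[0,\infty)$. Consequently,
\begin{equation}\label{eqdi}
d_i(r)\leq d_i(\lambda r)\leq\lambda d_i(r)\ \ (\lambda\geq1),\qquad
\frac{r^2}{2d_i(r)}\leq\int_{y_0}^{x_i(r)}e^{m_i}=\int_0^rL_i\leq\frac{r^2}{d_i(r)}.
\end{equation}

\begin{prop}\label{propex}
For any admissible $m_1,\dots,m_n$, there is a complete K\"ahler metric on $\C^n$ with positive bisectional curvature such that, for $p=0$ and all large $r$,
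$$c\leq\frac{V(r)}{r^{2n}}\prod_{i}d_i(r)\leq C,\qquad d_{z_i}(r)\leq Cd_i(r),\qquad r^2\bar S(r)\geq c\max_id_i(r).$$
\end{prop}
\begin{proof}
Let $K$ be a large constant. On $\C^n$, define
$$Y=\log(K+|z|^2),\qquad t=e^{Y/2},\qquad y_i=\log(|z_i|^2+t).$$
The $y_i$ are plurisubharmonic, and $Y/2\leq y_i\leq Y+1$. Put
$$H_i(s)=\frac{e^{m_i(\log s)}}s,\qquad\varphi_i(x,t)=x\int_0^1H_i(\sigma x+t)\log\frac1\sigma\,d\sigma.$$
For fixed $t$ we have $\partial_z\partial_{\bar z}\varphi_i(|z|^2,t)=H_i(|z|^2+t)$. Next let
$$\alpha(y)=(\log y)^3,\qquad\gamma(y)=m_1(y/2)-\alpha(3y/5).$$
On some half line $[y_*,\infty)$, both functions have derivative in $(0,1)$. Let $F''=e^\alpha$ and $G''=e^\gamma$, where $F,F',G,G'$ vanish at $y_*$. Our metric is $g_{i\bar j}=\Phi_{i\bar j}$, where
\begin{equation}\label{eqPhi}
\Phi=\sum_i\varphi_i(|z_i|^2,t)-\sum_{j\neq k}\Psi_{jk},\qquad\Psi_{jk}=F(y_j)G(y_k).
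\end{equation}

Fix a point of $\C^n$. We write $A\preceq B$ if $|A|\leq Y^CB$, and $A\ll B$ if $|A|\leq e^{-c(\log Y)^2}B$. Here $c$ and $C$ depend neither on the point nor on $K$. Since $Y\geq\log K$, we may take $Y$ as large as we like. At our point, set
$$h_i=e^{m_i(y_i)},\qquad\Lambda=e^{m_1(Y/2)},\qquad\epsilon_i=e^{Y/2-y_i},\qquad\nu_i=e^{(y_i-Y)/2},$$
$$W(y,y')=e^{\alpha(y)+\gamma(y')},\qquad W_{jk}=W(y_j,y_k),\qquad W=W(Y,Y).$$

\begin{claim}\label{cl4}
The following relations hold.
\begin{gather}
h_i\epsilon_i\preceq\Lambda\preceq h_i,\quad W_{jk}\ll\min(h_j,h_k),\quad W\nu_i^2\ll h_i,\quad\Lambda^2\ll W\cdot W(Y/2,Y),\label{eqa}\\
W_{jk}\epsilon_j\ll W(Y,y_k),\qquad W_{jk}\epsilon_k\ll W(y_j,Y),\label{eqb}\\
W(y_j,Y)\nu_k^2+W(Y,y_k)\nu_j^2+W\nu_j^2\nu_k^2\preceq W_{jk}.\label{eqc}
\end{gather}
In particular, $\Lambda\ll W$.
\end{claim}
\begin{proof}
Let $\psi$ be one of $\alpha,\gamma,m_i$. Since $0<\psi'<1$,
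$$e^{\psi(y_i)}\epsilon_i\leq e^{\psi(Y/2)},\qquad e^{\psi(Y)}\nu_i^2\leq Ce^{\psi(y_i)}.$$
For fixed $\lambda'>\lambda>0$, we also have
$$\alpha(\lambda Y)-\alpha(Y)=3\log\lambda\,(\log Y)^2+O(\log Y),\qquad m_i(\lambda'Y)-m_i(\lambda Y)\geq c(\log Y)^4.$$
These facts give (\ref{eqb}), (\ref{eqc}) and the first relation in (\ref{eqa}). For the others, note that
$$W(y,Y)=\Lambda\,e^{\alpha(y)-\alpha(3Y/5)}.$$
So $W(y_j,Y)\ll\Lambda$ if $y_j\leq0.55Y$, and $W(y_j,Y)\ll e^{m_1(y_j)}$ if $y_j\geq0.55Y$. In both cases $W_{jk}\ll h_j$. Next, $W_{jk}\preceq e^{\alpha(Y)+m_1(y_k/2)}\ll h_k$. The third relation follows from $W\ll e^{m_i(Y)}$. The fourth holds because $(3/5)^2<1/2$.
\end{proof}

To differentiate (\ref{eqPhi}), we regard its terms as functions of $(z,w)\in\C^{2n}$, with $t=(K+|w|^2)^{1/2}$. Then $\Phi$ is their restriction to the diagonal $w=z$. Using the values of $y_i$ and $Y$ at our point, introduce the constant vector fields
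$$\partial_i=e^{y_i/2}\frac\partial{\partial z_i},\qquad\partial_i'=e^{Y/2}\frac\partial{\partial w_i}.$$
The fields $D_i=\partial_i+\nu_i\partial_i'$ form a frame of the diagonal. In the next claim, a derivative means a product of at most four of the fields $\partial_i,\partial_i'$ and their conjugates, evaluated at our point.

\begin{claim}\label{cl5}
(a) $\partial_i\overline\partial_i\varphi_i=h_i$, and every derivative of $\varphi_i$ which involves $w$ is $\preceq\Lambda$.

(b) $\partial_j\overline\partial_j\partial_k\overline\partial_k\Psi_{jk}\geq cW_{jk}$. Every derivative of $\Psi_{jk}$ is $\preceq W_{jk}$, and it is $\preceq(\epsilon_j+\epsilon_k)W_{jk}$ if it involves $w$.
\end{claim}
\begin{proof}
The derivatives of $\log t$ and of $y_i$ are bounded, and those of $y_i$ which involve $w$ are $O(\epsilon_i)$. For $l\geq1$, let $\psi=(t\partial_t)^l\varphi_i$. We have $|(t\partial_t)^lH_i(b+t)|\leq Ct(b+t)^{-1}H_i(b+t)$. Since $m_i'\leq1/2$, for $x\leq Ce^Y$ we get
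$$|\psi(x,t)|\leq C\int_0^x\frac t{b+t}H_i(b+t)\log\frac xb\,db\leq CYe^{m_i(Y/2)}\preceq\Lambda.$$
Consider the disc of radius $e^{y_i/2}/4$ about our point in the $z_i$-plane. On it, $\partial_i\overline\partial_i\psi$ and its derivatives of each order are $O(h_i\epsilon_i)$, hence $\preceq\Lambda$. Part (a) follows from the interior estimates for the Poisson equation and the chain rule.

For (b), note that $F$ and its derivatives at $y_j$ are $\preceq e^{\alpha(y_j)}$, while $F',F''\geq ce^{\alpha(y_j)}$. Also $\partial_j\overline\partial_jF(y_j)=\epsilon_jF'+(1-\epsilon_j)F''$. The same holds for $G$ and $\gamma$.
\end{proof}

Let $X=\sum X^iD_i$, and put $|X|_h^2=\sum h_i|X^i|^2$ and $|X'|^2=\sum\nu_i^2|X^i|^2$. By (\ref{eqa}), $W|X'|^2\ll|X|_h^2$. So claims \ref{cl4} and \ref{cl5} give
$$X\overline X\Phi-|X|_h^2\preceq\Lambda|X'|\Big(|X'|+\sum_i|X^i|\Big)+\sum_{j\neq k}W_{jk}\big(|X^j|^2+|X^k|^2+|X'|^2\big)\ll|X|_h^2.$$
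Thus for large $K$, $g$ is a K\"ahler metric and
\begin{equation}\label{eqg}
\frac12\,g\leq\sum_iH_i(|z_i|^2+t)\,|dz_i|^2\leq2g.
\end{equation}

\begin{claim}\label{cl6}
For large $K$, the bisectional curvature of $g$ is positive.
\end{claim}
\begin{proof}
Let $(A_{ij})\neq0$ be a symmetric matrix and $v\in\C^n$. Consider the operator
$$P=\sum A_{ij}D_iD_j-\sum v_iD_i.$$
Complete the square in the formula $R_{i\bar jk\bar l}=-\Phi_{i\bar jk\bar l}+g^{p\bar q}\Phi_{ik\bar q}\Phi_{p\bar j\bar l}$. In the frame $D_i$, this gives
$$\sum R_{i\bar jk\bar l}A_{ik}\overline{A_{jl}}=\max_v\,(-P\overline P\Phi).$$
The bisectional curvature is the case in which $A$ is the symmetric product of two nonzero vectors. So it suffices to find one $v$ with $P\overline P\Phi<0$. Put
$$X_i=A_{ii}\partial_i+2\sum_j\nu_jA_{ij}\partial_j',\qquad v_i=X_i\log H_i(|z_i|^2+t),$$
where $v_i$ is evaluated at our point. Also put
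$$b_i^2=\sum_j\nu_j^2|A_{ij}|^2,\qquad a_i^2=|A_{ii}|^2+\epsilon_ib_i^2,\qquad\lambda=\sum_{j,k}\nu_j\nu_k|A_{jk}|+\sum_j\nu_ja_j,$$
$$\G=\sum_ih_ia_i^2+\sum_{j\neq k}W_{jk}|A_{jk}|^2>0.$$
By (\ref{eqa}) and (\ref{eqc}),
\begin{equation}\label{eqG}
\Lambda a_i^2\preceq\G,\qquad W\lambda^2\preceq\G,\qquad\big(W(y_i,Y)+W(Y,y_i)\big)b_i^2\preceq\G.
\end{equation}

We first treat $\varphi_i$. Direct computation gives $b_i^2\leq t^{-1}X_i\overline X_it\leq2b_i^2$. Since $e^{y_i}=|z_i|^2+t$, it follows that
$$a_i^2\leq X_i\overline X_iy_i+|X_iy_i|^2\leq2a_i^2.$$
Both terms in the middle are nonnegative. As $\log H_i=m_i(y_i)-y_i$, we obtain $|v_i|\leq2a_i$ and
$$-X_i\overline X_i\log H_i=(1-m_i')X_i\overline X_iy_i-m_i''|X_iy_i|^2\geq(Y+1)^{-2}a_i^2.$$
On functions of $(z_i,w)$, we have $P=\partial_i(X_i-v_i)+P'$. Here $P'$ differentiates only in $w$, and its coefficients are $O(\lambda)$. By the choice of $v_i$,
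$$(X_i-v_i)(\overline X_i-\overline v_i)\,\partial_i\overline\partial_i\varphi_i=h_i\,X_i\overline X_i\log H_i.$$
So claim \ref{cl5}(a) gives
\begin{equation}\label{eqblock}
-P\overline P\varphi_i\geq(Y+1)^{-2}h_ia_i^2-Y^C\Lambda\lambda(\lambda+a_i+b_i).
\end{equation}
By (\ref{eqG}),
$$\Lambda\lambda^2\preceq\frac\Lambda W\,\G,\qquad\Lambda\lambda a_i\preceq\Big(\frac\Lambda W\Big)^{\frac12}\G,\qquad\Lambda\lambda b_i\preceq\frac{\Lambda\,\G}{(W\cdot W(Y/2,Y))^{1/2}}.$$
By claim \ref{cl4}, the error term in (\ref{eqblock}) is $\ll\G$.

Next we treat $\Psi_{jk}$. On functions of $(z_j,z_k,w)$, the operator $P-2A_{jk}\partial_j\partial_k$ has two kinds of terms. Those without $w$ have coefficients $O(a_j+a_k)$. Those with $w$ have coefficients $O(b_j+b_k+\lambda)$. By claim \ref{cl5}(b) and the Cauchy-Schwarz inequality,
\begin{equation}\label{eqmix}
P\overline P\Psi_{jk}\geq cW_{jk}|A_{jk}|^2-Y^CW_{jk}\big(a_j^2+a_k^2+(\epsilon_j+\epsilon_k)(b_j^2+b_k^2+\lambda^2)\big).
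\end{equation}
We have $\epsilon_ib_i^2\leq a_i^2$, and $W_{jk}(a_j^2+a_k^2)\ll\G$ by (\ref{eqa}). The remaining errors are $W_{jk}\epsilon_jb_k^2$, $W_{jk}\epsilon_kb_j^2$ and $W_{jk}(\epsilon_j+\epsilon_k)\lambda^2$. They are $\ll\G$ by (\ref{eqb}) and (\ref{eqG}). Adding up (\ref{eqblock}) and (\ref{eqmix}), we find
$$-P\overline P\Phi\geq\big((Y+1)^{-2}-e^{-c(\log Y)^2}\big)\G>0.\qedhere$$
\end{proof}

Now fix $K$. It remains to compute the geometry at infinity. Consider the polydiscs
$$\Omega_r=\{z:\log|z_i|^2\leq x_i(r),\ 1\leq i\leq n\}.$$
The $H_i$ are decreasing. So by (\ref{eqg}), the segment from $0$ to a point of $\Omega_r$ has length at most $Cr$, for $r\geq1$. Conversely, $|Xy_i|\leq|X^i|+\epsilon_i|X'|$, and $h_i\epsilon_i|X'|^2\ll|X|_h^2$ by (\ref{eqa}). Hence $R_i(y_i)$ has bounded gradient. This function is proper, so $g$ is complete. Moreover, for large $r$,
$$B_{cr}\subset\Omega_r\subset B_{Cr}.$$
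Together with (\ref{eqdi}), this gives $d_{z_i}(r)\leq x_i(Cr)-x_i(cr)\leq Cd_i(r)$. By (\ref{eqg}) and (\ref{eqdi}), it also gives the upper bound for $V(r)$.

By admissibility, $R_j((1+\delta)y)/R_i(y)\to\infty$ for each $\delta>0$. So $x_i(r)/x_j(r)\to1$. Let $U_j$ be the annulus $\frac23x_j(r)\leq\log|z_j|^2\leq x_j(r)$. If $r$ is large, $z\in\Omega_r$ and $z_j\in U_j$, then $t\leq|z_j|^2$. Thus $H_j(|z_j|^2+t)$ is comparable to $H_j(|z_j|^2)$. As $m_j$ is increasing, (\ref{eqdi}) shows that the Euclidean integral of $H_j(|z_j|^2)$ over $U_j$ is at least $cr^2/d_j(r)$. This proves the lower bound for $V(r)$.

Finally, let $u=-\log\det g$, so that $dd^cu=\Ric\geq0$. Fix $i$, and fix $z_j\in U_j$ for all $j\neq i$. Then $u$ is a convex function of $x=\log|z_i|^2$. By (\ref{eqg}), on $U_i$ it equals $x-m_i(x)+\mathrm{const}+O(1)$. So its slope at $x_i(r)$ is at least $1/3$. Hence the integral of $u_{i\bar i}$ over the disc $\log|z_i|^2\leq x_i(r)$ is at least $c$. By (\ref{eqg}), $S\det g\geq c\,u_{i\bar i}\prod_{j\neq i}H_j$. Therefore
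$$\int_{\Omega_r}S\geq c\prod_{j\neq i}\frac{r^2}{d_j(r)}.$$
Dividing by $V(Cr)$ and using (\ref{eqdi}), we get $r^2\bar S(r)\geq cd_i(r)$.
\end{proof}

\emph{Proof of theorem \ref{thm3}:}
Take $y_0$ large, $Y_1>y_0$, and $Y_{k+1}=e^{Y_k}$. Let $\delta_k=1/\log Y_k$. Let $I_k=\{2,\dots,n\}$ for odd $k$, and $I_k=\{1\}$ for even $k$. Define $m_i$ by
$$m_i(y_0)=0,\qquad m_i'(y)=\frac{(\log y)^4}y+\beta_i(y).$$
Here $\beta_i$ is smooth and nonincreasing, starts with the value $\delta_1$, and is constant except on a sequence of unit intervals. On the $k$-th interval it drops from $\delta_k$ to $\delta_{k+1}$, with a fixed smooth profile. This interval begins at $Y_k$ if $i\in I_k$, and at $Y_k^*=Y_k+4(\log Y_k)^2$ if $i\notin I_k$. The $k$-th drop changes $m_i-m_j$ by at most $4\log Y_k$. So the $m_i$ are admissible. Let $g$ be the metric given by proposition \ref{propex}.

Write $\approx$ for equality up to a factor bounded by a power of $\log Y_k$. Only the earlier drops affect $m_i(Y_k)-m_j(Y_k)$, so $e^{m_i(Y_k)}\approx e^{m_j(Y_k)}$. Put
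$$s_k=Y_k\,e^{m_1(Y_k)/2}.$$
Since $\delta_k\leq m_1'\leq1/2$ on $[y_0,Y_k]$, we have $\log s_k\approx Y_k$.

Suppose $i\in I_k$, and let $y=Y_k+Y_k(\log Y_k)^{-4}$. Then $m_i(y)-m_i(Y_k)=O(1)$. So $R_i(y)\approx s_k$, and $d_i(R_i(y))=R_i(y)e^{-m_i(y)/2}\approx Y_k$. By (\ref{eqdi}), $d_i(s_k)\approx Y_k$.

Suppose $i\notin I_k$. Then $R_i(Y_k^*)\geq cY_k^2e^{m_i(Y_k)/2}>s_k$ for large $k$. So $m_i'\geq\delta_k$ on $[y_0,x_i(s_k)]$, which gives $d_i(s_k)\leq2/\delta_k$. As $d_i$ is nondecreasing, $d_i(s_k)\approx1$.

Proposition \ref{propex} now gives $V(s_k)\approx s_k^{2n}Y_k^{-|I_k|}$. For odd $k$, we have $|I_k|=n-1$ and $d_{z_1}(s_k)\leq C\log Y_k$. This is the first inequality of the theorem. For even $k$, we have $|I_k|=1$ and $s_k^2\bar S(s_k)\geq Y_k(\log Y_k)^{-C}$. This is the second. \qed

\section{\bf{Proof of the corollaries}}

\emph{Proof of corollary \ref{cor1}:}
Restrict the integral in (\ref{eqmain}) to $[r/2,r]$. As $V$ and $d_f$ are nondecreasing, we get the first inequality. The monotonicity of $d_f$ also gives $\log M_f(r)\leq Cd_f(r)\log r$. This implies the second. \qed

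\medskip

\emph{Proof of corollary \ref{cor2}:}
Apply proposition \ref{propZ} with $Z=M$ at the radius $R$. By volume comparison, $s^{2n}/V(s)$ is nondecreasing. So the part of the integral over $[r,R]$ is at least $r^2V(r)^{-1/n}\log(R/r)$. This proves the inequality. For the last statement, take $R=r^2$. \qed

\end{document}
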